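# Caffarelli-type regularity for the complex Monge–Ampère equation on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(\omega+dd^c\varphi)^n=e^F\omega^n$ on a compact Kähler manifold of dimension $n\ge2$. If $F$ is merely bounded, we prove that $\varphi\in W^{2,1+\varepsilon}$ and that $\varphi\in C^\gamma$ for some $\gamma>2/n$. The threshold $2/n$ is sharp. In particular, the $C^{1,\alpha}$ estimate for bounded $F$ asked for by Chen and Cheng holds on surfaces and fails in every higher dimension. We also prove that $\varphi\in W^{2,p}$ for all $p<\infty$ if $F$ is continuous, and that $\varphi\in C^2$ if $F$ is Dini continuous.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$ with $\int_X\omega^n=1$. Write $dd^c=i\partial\bar\partial$ and $\omega_u=\omega+dd^cu$. We study the bounded $\omega$-plurisubharmonic solution of
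$$
\omega_\varphi^n=e^F\omega^n,\qquad \sup_X\varphi=0,\qquad\text{where }\ \|F\|_{L^\infty}\le K,\quad\int_Xe^F\omega^n=1. \tag{1.1}
$$

Strictly convex solutions of the real Monge–Ampère equation have a complete regularity theory. A density between positive constants gives $C^{1,\alpha}$ regularity [C2] and $W^{2,1+\varepsilon}$ regularity [DF, DFS, S]. A continuous positive density gives $W^{2,p}$ for all $p$, and a Hölder density gives $C^{2,\alpha}$ [C1]. The proofs rest on the geometry of convex sections, which is not available for plurisubharmonic functions.

Chen and Cheng [CC, Conjecture 1.1], following Chen and He [CH], asked two questions about (1.1). Is there a $C^{1,\alpha}$ estimate when $F$ is only bounded? Is there a $C^{2,\alpha}$ estimate when $F\in C^\alpha$? Li, Wang and Zheng [LWZ] recently answered the second question affirmatively. Their theorem has since been extended to the Dirichlet problem [HZ] and to Hessian equations on Hermitian manifolds [JLZ].

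We answer the first question and prove the analogues of the other real results. To our knowledge, the best previous results below the Hölder class were as follows.

| Hypothesis on $F$ | Best previous result | This paper |
|---|---|---|
| bounded | $C^\gamma$ for $\gamma<2/n$ [HuZ]; $W^{1,p}$ for all $p$ if $n=2$ [CC] | $W^{2,1+\varepsilon}$, and $C^\gamma$ for some $\gamma>2/n$ |
| continuous | $W^{1,p}$ for all $p$ [CC] | $W^{2,p}$ for all $p$ |
| Dini | Lipschitz [CC] | $C^2$ |

The estimate of Hu and Zhou [HuZ] was also announced by McCleerey. Cheng and Xu [CX] proved an interior $W^{2,p}$ estimate under the additional hypothesis that the solution is uniformly close to a smooth strictly plurisubharmonic one.

For $1<\gamma<2$ we write $C^\gamma=C^{1,\gamma-1}$.

**Theorem 1 (bounded density).**

(a) *There is $c_n>0$ such that, with $\varepsilon=c_ne^{-2K}$, the solution of (1.1) satisfies $\|\varphi\|_{W^{2,1+\varepsilon}}\le C(X,\omega,K)$.*

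(b) *There is $\gamma=\gamma(X,\omega,K)>2/n$ such that $\|\varphi\|_{C^\gamma}\le C(X,\omega,K)$. For $n=2$ this is a $C^{1,\alpha}$ estimate.*

(c) *On every $(X,\omega)$, and for every $\gamma\in(2/n,2)$, there is a bounded $F$, smooth outside one point, for which $\varphi\notin C^\gamma$. In particular, for $n\ge3$ the solution need not be Lipschitz.*

**Theorem 2 (continuous density).** *For every $p<\infty$ there is $\delta_0=\delta_0(p,K)>0$ such that, if $\|F-G\|_{L^\infty}\le\delta_0$ for some smooth $G$, then*
$$\|\varphi\|_{W^{2,p}}\le C(X,\omega,K,p,\|G\|_{C^2}).$$
*In particular, if $F$ is continuous, then $\varphi\in W^{2,p}\cap C^{1,\alpha}$ for all $p<\infty$ and $\alpha<1$. The bounds depend on $F$ only through $K$ and its modulus of continuity.*

**Theorem 3 (Dini density).** *Suppose that $F$ has a nondecreasing modulus of continuity $\varpi$ with $\int_0^1\varpi(r)\,dr/r<\infty$. Then $\varphi\in C^2(X)$, and*
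$$\|\varphi\|_{C^2}\le C,\qquad C^{-1}\omega\le\omega_\varphi\le C\omega,\qquad C=C(X,\omega,K,\varpi).$$

Together with Y. Wang's $C^{2,\alpha}$ estimate under a Laplacian bound [WY], Theorem 3 contains the theorem of [LWZ]. Our results are necessarily global. Wang and Wang [WW] constructed a continuous solution of $\det(u_{i\bar j})=1$ on a bounded hyperconvex domain, with zero boundary values, that is neither Dini continuous nor in $W^{2,1}_{\rm loc}$.

**Method.** The main observation, Lemma 3.1, is that certain auxiliary Hessian equations preserve a lower bound for the Monge–Ampère density. We use it in two ways.

First, an obstacle problem for the background Laplacian truncates $\operatorname{tr}_\omega\omega_\varphi$ at any large height, while preserving positivity and essentially preserving the lower volume bound. This replaces the covering by sections and gives both Sobolev estimates. Obstacle problems were recently used in place of the Calderón–Zygmund decomposition, for linear operators, in [OSS].

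Second, a $\sigma_{n-1}$ equation yields a quantitative strict plurisubharmonicity (Proposition 5.2), the analogue of Caffarelli's strict convexity. This step was suggested by the positivity of fibrewise Kähler–Einstein metrics [Sch, P].

We also use Berman's regularization [B], an elliptic counterpart of the flows in [LWZ, HuZ]. The interpolation at the end of Section 5 follows those two papers. A dyadic comparison of second-order maxima, as in Section 6, appears for Hölder data in [JLZ].

## 2. Preliminaries

For a Kähler form $\alpha$, let $\xi_1,\dots,\xi_n$ be its eigenvalues relative to $\omega$, and let $\sigma_k(\alpha)$ be their $k$-th elementary symmetric function. Put $q(\alpha)=\operatorname{tr}_\alpha\omega=\sum\xi_i^{-1}$. Then
$$\sigma_1(\alpha)=\operatorname{tr}_\omega\alpha,\qquad \sigma_{n-1}=\sigma_nq,\qquad \sigma_1\le n\sigma_nq^{n-1},\qquad \omega\le q(\alpha)\,\alpha .$$
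We write $\Delta_\alpha=\operatorname{tr}_\alpha dd^c$ and $\Delta=\Delta_\omega$. Riemannian metrics are scaled so that these are their Laplace–Beltrami operators. Unmarked integrals, and volumes $|E|$, refer to $\omega^n$. A *Kähler potential* is a smooth $u$ with $\omega_u>0$.

We use the following known results.

**(F1)** [A, Y] For smooth $F$, the solution of (1.1) is a Kähler potential. For $t>0$ and smooth $f$, the equation $\omega_u^n=e^{u/t+f}\omega^n$ has a unique solution among Kähler potentials.

**(F2)** [K1, K2, K3] Equation (1.1) has a unique bounded solution. It is Hölder continuous, with exponent and norm controlled by $X,\omega,K$.

**(F3)** (Aubin–Yau and Chern–Lu inequalities [A, Y, L].) There is $B=B(X,\omega)\ge1$, with $\operatorname{Ric}\omega\ge-B\omega$, such that every Kähler form $\alpha$ with $\alpha^n=e^D\omega^n$ satisfies
$$\Delta_\alpha\log\sigma_1\ge\frac1{\sigma_1}\sum_iD_{i\bar i}-Bq, \tag{2.1}$$
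$$\Delta_\alpha\log q\ge-\frac1q\sum_i\frac{D_{i\bar i}}{\xi_i^2}-Bq. \tag{2.2}$$
Here the frame is $\omega$-unitary and diagonalizes $\alpha$.

**(F4)** [TWWY] For a Kähler potential solving $\sigma_k(\omega_u)=e^f$, bounds on $\|u\|_\infty$, on $\Delta u$ and on a Hölder norm of $f$ give a $C^{2,a}$ bound for some $a>0$.

**(F5)** [Ko, W] Consider a concave uniformly elliptic equation $\mathcal F(D^2u)=f$ with $f$ Dini continuous. Then $D^2u$ has an interior bound and an interior modulus of continuity. These depend only on the structure constants, $\|u\|_\infty$, $\|f\|_\infty$ and the modulus of $f$.

**Reduction to smooth data.** Let $F^{(r)}$ be obtained by mollifying $F$ at scale $r$ in finitely many charts and patching with a partition of unity. Then $\|F^{(r)}\|_\infty\le K$ and $\|F^{(r)}\|_{C^k}\le C_kKr^{-k}$. If $F$ has modulus $\varpi$, then $\|F-F^{(r)}\|_\infty\le\varpi(r)$, and $F^{(r)}$ has modulus $s\mapsto\varpi(Cs)+CKs$.

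After adding constants that tend to zero, the $F^{(r)}$ satisfy the normalization in (1.1). The corresponding solutions converge uniformly to $\varphi$, by (F2) and the continuity of the Monge–Ampère operator under uniform limits [BT]. It therefore suffices to prove Theorems 1(a), 1(b), 2 and 3 as a priori estimates, including a modulus of continuity for $D^2\varphi$ in Theorem 3.

*In Sections 3–6, $F$ and $\varphi$ are smooth.* Unless stated otherwise, constants $c,C>0$ depend only on $X,\omega,K$.

## 3. Hessian equations that preserve a lower volume bound

**Lemma 3.1.** *Let $k\in\{1,n-1\}$. Let $G\le F$ be smooth with $dd^cG\ge-N\omega$, where $N\ge0$, and put $b=B+N$. Let $0<\kappa<1$, and let $\Gamma:\mathbb R\to\mathbb R$ be smooth and concave with $\Gamma'\ge b/\kappa$. Then there is a Kähler potential $w$ such that*
$$\log\sigma_k(\omega_w)=b\varphi+\Gamma(w-\varphi), \tag{3.1}$$
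*and it satisfies*
$$\omega_w^n\ge(1-\kappa)^ne^G\omega^n. \tag{3.2}$$

*Proof.* We first show that every Kähler potential solving (3.1) satisfies (3.2). Write $\omega_w^n=e^D\omega^n$ and $q=q(\omega_w)$. Since $\log\sigma_{n-1}=D+\log q$, (F3) gives, for either value of $k$,
$$\Delta_{\omega_w}\log\sigma_k\ge\sum_ic_iD_{i\bar i}-Bq,\qquad 0\le c_i\le\xi_i^{-1}.$$
Indeed, we may take $c_i=1/\sigma_1$ for $k=1$ and $c_i=\xi_i^{-1}-\xi_i^{-2}/q$ for $k=n-1$. At a minimum point of $D-G$ we have $D_{i\bar i}\ge-N$, and therefore
$$\Delta_{\omega_w}\log\sigma_k\ge-bq.$$

Put $\tau=\operatorname{tr}_{\omega_w}\omega_\varphi$. Equation (3.1) and the concavity of $\Gamma$ give
$$\Delta_{\omega_w}\log\sigma_k\le b(\tau-q)+\Gamma'(w-\varphi)\,(n-\tau).$$
At the minimum point we conclude that
$$\tau\le\frac{n\Gamma'}{\Gamma'-b}\le\frac n{1-\kappa}.$$
By the arithmetic–geometric mean inequality, $e^{F-D}\le(1-\kappa)^{-n}$ there. Since $G\le F$, this proves (3.2).

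For existence, replace $(\varphi,G)$ by $(\theta\varphi,\theta G)$ with $0\le\theta\le1$. Concavity of $\log\det$ gives $\omega_{\theta\varphi}^n\ge e^{\theta G}\omega^n$, so the preceding argument applies for each $\theta$. At $\theta=0$, the constant $w=\Gamma^{-1}(\log n)$ is a solution. The linearization is elliptic with zeroth-order coefficient $-\Gamma'<0$. Hence the set of $\theta$ for which a Kähler solution exists is open.

To see that this set is closed, we need bounds uniform in $\theta$, which may depend on all the smooth data. Evaluating the equation at the extrema of $w-\theta\varphi$ bounds $\|w\|_\infty$. Hence $\sigma_k(\omega_w)$ is bounded above, while $\sigma_n(\omega_w)$ is bounded below by (3.2).

These two bounds confine the eigenvalues to a compact subset of $(0,\infty)$. For $k=1$ this is clear. For $k=n-1$, the bound on $q=\sigma_{n-1}/\sigma_n$ bounds the eigenvalues below, and the bound on $\sigma_{n-1}$ then bounds them above. In particular $w$ is bounded in $C^1$. Now (F4) and Schauder theory bound all derivatives of $w$, which proves closedness. ∎

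## 4. The Sobolev estimates

Write $\mu=\omega_\varphi^n$.

**Proposition 4.1 (truncation).** *Let $G$ be smooth, with $G\le F\le G+\delta$ and $dd^cG\ge-N\omega$, and let $0<\kappa\le\frac12$. There are constants $s_0,C_*$, depending only on $X,\omega,K,N,\kappa$, and a smooth function $\chi$ with $C_*^{-1}\le\chi\le C_*$, such that the following holds.*

*Put $\rho=\chi\operatorname{tr}_\omega\omega_\varphi$. For each $s\ge s_0$ there are an open set $\Omega$ and a semipositive $(1,1)$-form $\alpha$ with bounded measurable coefficients such that:*

1. *$\alpha=\omega_\varphi$ a.e. outside $\Omega$;*
2. *$\chi\operatorname{tr}_\omega\alpha\le2s$ a.e. on $X$, and $\chi\operatorname{tr}_\omega\alpha\ge s/2$ a.e. on $\Omega$;*
3. *$\alpha^n\ge e^{-\delta-2n\kappa}\omega_\varphi^n$ a.e.;*
4. *$\int_\Omega\operatorname{tr}_{\omega_\varphi}\alpha\,d\mu=n\,\mu(\Omega)$;*
5. *$\frac s4|\Omega|\le\int_\Omega\rho\le3s|\Omega|$.*

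*Proof.* Put $b=B+N$, $A=b/\kappa$ and $\eta=1/(5A)$. By (F2), there is a smooth $\phi$ with $|\phi-\varphi|\le\eta$ and $\|\phi\|_{C^2}\le C(X,\omega,K,\eta)$. Set $\chi=e^{-b\phi}$. Choose $s_0$, with the stated dependence, so that
$$s_0e^{b\varphi}>n+\Delta\phi\ \text{ on }X,\qquad s_0\ge4\|\Delta\chi\|_\infty .$$

Fix a smooth concave nondecreasing function $\zeta$ that vanishes on $[0,\infty)$ and tends to $-\infty$ at $-\infty$. For $j\ge1$, apply Lemma 3.1 with $k=1$ and
$$\Gamma(x)=\log s+Ax+\zeta(jx).$$
We obtain Kähler potentials $w_j=\varphi+v_j$ satisfying (3.2) and
$$\operatorname{tr}_\omega\omega_{w_j}=s\exp\big(b\varphi+Av_j+\zeta(jv_j)\big). \tag{4.1}$$

At a maximum point of $w_j-\phi$, the left side is at most $n+\Delta\phi$. By the choice of $s_0$, we have $v_j<0$ at that point. Thus $v_j\le2\eta$ on $X$, and
$$\chi\operatorname{tr}_\omega\omega_{w_j}\le se^{3A\eta}\le2s. \tag{4.2}$$
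By (3.2), the left side of (4.1) has a positive lower bound independent of $j$. So $\zeta(jv_j)$ is bounded below, and $v_j\ge-O(1/j)$.

The functions $v_j$ and $\Delta v_j$ are bounded independently of $j$. A subsequence therefore converges uniformly, and weakly in every $W^{2,p}$, to a function $v$ with $0\le v\le1$. Define
$$\Omega=\{v>0\},\qquad \alpha=\omega_\varphi+dd^cv.$$
The second derivatives of a $W^{2,p}$ function vanish a.e. on its zero set, which gives (1).

Semipositivity, (3.2) and (4.2) together define a closed convex set of forms at each point, so they pass to the weak limit. This gives the upper bound in (2). It also gives (3), because $(1-\kappa)^n\ge e^{-2n\kappa}$. On a compact subset of $\Omega$ we have $\zeta(jv_j)=0$ for large $j$. Hence $\chi\operatorname{tr}_\omega\alpha\ge se^{-b\eta}\ge s/2$ on $\Omega$.

Statement (4) follows from (1) and $\int_Xdd^cv\wedge\omega_\varphi^{n-1}=0$. Finally,
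$$\left|\int_\Omega(\chi\operatorname{tr}_\omega\alpha-\rho)\right|=\left|\int_X\chi\Delta v\right|=\left|\int_\Omega v\Delta\chi\right|\le\frac s4|\Omega|.$$
Together with (2), this gives (5). ∎

By (1) and (2), the set $\{\rho>2s\}$ is contained in $\Omega$ up to a null set.

**Proof of Theorem 1(a).** Apply Proposition 4.1 with $G=-K$, $\delta=2K$, $N=0$ and $\kappa=\frac12$. By (4) and Chebyshev's inequality, $\operatorname{tr}_{\omega_\varphi}\alpha\le2n$ on a subset of $\Omega$ of $\mu$-measure at least $\mu(\Omega)/2$. On that subset $\alpha\le2n\,\omega_\varphi$, so (2) gives $\rho\ge s/(4n)$. Consequently
$$|\Omega|\le2e^{2K}\,|\{\rho\ge s/(4n)\}|.$$
By (5),
$$\int_{\{\rho>2s\}}\rho\le6e^{2K}s\,|\{\rho\ge s/(4n)\}|\qquad(s\ge s_0).$$

Multiply by $\varepsilon s^{\varepsilon-1}$, where $0<\varepsilon\le1$, and integrate over $s\ge s_0$. Fubini's theorem gives
$$2^{-\varepsilon}\int\rho^{1+\varepsilon}-s_0^\varepsilon\int\rho\le6\varepsilon e^{2K}(4n)^{1+\varepsilon}\int\rho^{1+\varepsilon}.$$
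For $\varepsilon=e^{-2K}/(400n^2)$, the coefficient on the right is at most $\frac14$. Since $\int\rho\le nC_*$, we obtain $\int\rho^{1+\varepsilon}\le C$. Thus $\Delta\varphi$ is bounded in $L^{1+\varepsilon}$, and the Calderón–Zygmund estimate for $\Delta$ completes the proof. ∎

**Proof of Theorem 2.** We may assume $p\ge2$. Put $\delta=2\delta_0\le1$ and replace $G$ by $G-\delta_0$, so that $G\le F\le G+\delta$. Apply Proposition 4.1 with $\kappa=\delta/(2n)$.

Let $\nu_1,\dots,\nu_n$ be the eigenvalues of $\alpha$ relative to $\omega_\varphi$. By (3) and (4),
$$\int_\Omega\sum_i(\nu_i-1-\log\nu_i)\,d\mu\le2\delta\,\mu(\Omega).$$
Every summand is nonnegative. At almost every point of $\{\rho>4s\}$, (2) gives $\operatorname{tr}_\omega\alpha<\frac12\operatorname{tr}_\omega\omega_\varphi$. At such a point some $\nu_i$ is less than $\frac12$, so the integrand is at least $\log2-\frac12>\frac16$. Hence
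$$|\{\rho>4s\}|\le12e^{2K}\delta\,|\Omega|.$$
By (5), we have $\frac s4|\Omega|\le\frac s8|\Omega|+\int_{\{\rho>s/8\}}\rho$. Therefore
$$|\{\rho>4s\}|\le\frac{96e^{2K}\delta}{s}\int_{\{\rho>s/8\}}\rho\qquad(s\ge s_0).$$

Multiplying by $ps^{p-1}$ and integrating over $s\ge s_0$ gives
$$4^{-p}\int\rho^p-s_0^p\le24e^{2K}8^p\delta\int\rho^p .$$
If $\delta\le e^{-2K}32^{-p}/48$, then $\int\rho^p\le2(4s_0)^p$. The Calderón–Zygmund estimate gives the $W^{2,p}$ bound. For continuous $F$, take $G=F^{(r)}$ with $r$ small, and use Sobolev embedding for the $C^{1,\alpha}$ bound. ∎

## 5. Strict plurisubharmonicity and the Hölder estimate

For $\lambda,m>0$, a *$(\lambda,m)$-barrier* is a smooth function $y$ such that
$$0\le y\le m,\qquad dd^cy\le\omega_\varphi-\lambda\omega .$$
Equivalently, $\psi=\varphi-y$ satisfies $\varphi-m\le\psi\le\varphi$ and $\omega_\psi\ge\lambda\omega$. A barrier remains one if $\lambda$ is decreased or $m$ is increased.

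For $\lambda\le1$, the function $\lambda(\varphi-\inf\varphi)$ is a barrier with $m\le C\lambda$. We will improve this linear relation by a power.

### 5.1. Regularization and a weighted Schwarz lemma

Let $G$ be smooth with $|F-G|\le\delta$ and $-N\omega\le dd^cG\le N\omega$, and put $b=B+N$. For $t>0$, let $\varphi_t$ be the Kähler potential given by (F1) for which $\omega_t:=\omega_{\varphi_t}$ satisfies
$$\omega_t^n=e^{h_t+G}\omega^n,\qquad h_t=\frac{\varphi_t-\varphi}{t}. \tag{5.1}$$
Write $\Delta_t=\Delta_{\omega_t}$ and $q_t=q(\omega_t)$. We have
$$dd^ch_t=\frac{\omega_t-\omega_\varphi}t,\qquad |h_t|\le\delta . \tag{5.2}$$
The bound follows by evaluating (5.1) at the extrema of $h_t$. Since $dd^c(h_t+G)\le\omega_t/t+N\omega$, inequality (2.2) gives
$$\Delta_t\log q_t\ge-\frac1t-bq_t. \tag{5.3}$$

**Lemma 5.1.** *Let $y$ be a $(\lambda,m)$-barrier, let $0<t\le m$, and set $Y=y+t(h_t+\delta+1)$. Then*
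$$t\le Y\le y+(2\delta+1)t,\qquad dd^cY\le\omega_t-\lambda\omega. \tag{5.4}$$
*If $\delta\le L$ and $bm\le L\lambda$, then*
$$q_t\le C(n,L)\,\frac{Y}{\lambda t}.$$

*Proof.* The inequalities (5.4) follow from (5.2). They imply $\Delta_tY\le n-\lambda q_t$. At a maximum point of
$$\Phi=\log q_t-\log Y-bY/\lambda,$$
inequality (5.3) gives
$$0\ge-\frac1t-bq_t+\frac{\lambda q_t-n}{Y}+bq_t-\frac{nb}\lambda .$$
Since $Y\ge t$ and $bt\le L\lambda$, it follows that $q_t/Y\le(1+n+nL)/(\lambda t)$ at that point. The same quantity therefore bounds $e^\Phi$ on $X$. Finally, $bY/\lambda\le(2L+2)L$ everywhere. ∎

### 5.2. Improving a barrier

**Proposition 5.2.** *There are $\beta\in(0,1)$ and $c>0$, depending only on $X,\omega,K$, such that a $(ct^{1-\beta},t)$-barrier exists for every $0<t\le1$.*

*Proof.* By (F2), fix $C_0\ge1$ with $\operatorname{osc}\varphi\le C_0$. Suppose that $y$ is a $(\lambda,m)$-barrier with
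$$m\le C_0\lambda,\qquad m\le\frac1{2B}. \tag{5.5}$$
Let $0<t\le m$. The constants below are independent of $y,\lambda,m,t$.

*Step 1: an auxiliary function.* Apply Lemma 3.1 with $k=n-1$, $G=-K$, $N=0$, $\kappa=\frac12$ and $\Gamma(x)=x/t-\log\lambda$. This is allowed because $1/t\ge2B$. With $H=(w-\varphi)/t$, we obtain
$$\sigma_{n-1}(\omega_w)=\lambda^{-1}e^{B\varphi+H},\qquad \sigma_n(\omega_w)\ge C_1^{-1},\qquad C_1=2^ne^K .$$
Since $\varphi\le0$, we have $q(\omega_w)\le C_1e^H/\lambda$, and so $C_1e^H\omega_w\ge\lambda\omega$. The positive function $Q=C_1te^H$ therefore satisfies
$$dd^cQ\ge C_1e^H(\omega_w-\omega_\varphi)\ge\lambda\omega-\frac Qt\,\omega_\varphi. \tag{5.6}$$

*Step 2: an upper bound for $Q$.* Take the regularization (5.1) with $G=0$ and $\delta=K$, and let $Y$ be as in Lemma 5.1. Consider a maximum point of
$$H-h_t-\log Y=\frac{w-\varphi_t}t-\log Y.$$
At that point, (5.4) gives
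$$\omega_w\le\omega_t+t\,dd^c\log Y\le\omega_t+\frac tY\,dd^cY\le2\omega_t .$$
Hence, by Lemma 5.1, at the same point
$$\lambda^{-1}e^{B\varphi+H}\le2^{n-1}\sigma_{n-1}(\omega_t)=2^{n-1}e^{h_t}q_t\le\frac{CY}{\lambda t}.$$
Since $\varphi$ and $h_t$ are bounded, $e^{H-h_t}/Y\le C/t$ at the maximum point, and hence on all of $X$. By (5.4), there is $A=A(X,\omega,K)\ge1$ such that
$$0<Q\le A(y+t). \tag{5.7}$$

*Step 3: a better barrier.* Now choose $t=m/(2A)$, and define
$$y'=\frac{A(y+t)-Q}{2A(A+1)},\qquad\theta=\frac{A+\frac12}{A+1}<1 .$$
By (5.7), we have $0\le y'\le\theta m/(2A)$. We also have $Q/t\le A(2A+1)$, so $A+Q/t\le2A(A+1)$. Using (5.6), we find
$$dd^cy'\le\frac{(A+Q/t)\,\omega_\varphi-(A+1)\lambda\omega}{2A(A+1)}\le\omega_\varphi-\frac\lambda{2A}\,\omega .$$
Thus $y'$ is a $\big(\frac{\lambda}{2A},\frac{\theta m}{2A}\big)$-barrier. These parameters again satisfy (5.5).

*Step 4: iteration.* Start with $m_0=1/(2B)$, $\lambda_0=m_0/C_0$ and $y=\lambda_0(\varphi-\inf\varphi)$. We obtain barriers with
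$$\lambda_j=\lambda_0(2A)^{-j},\qquad m_j=m_0\Big(\frac\theta{2A}\Big)^j .$$
Define $\beta\in(0,1)$ by $(\theta/(2A))^{1-\beta}=1/(2A)$, so that $\lambda_j=\lambda_0(m_j/m_0)^{1-\beta}$. Given $t\in(0,1]$, take the first $j$ with $m_j\le t$. Then $m_j\ge ct$, and the proposition follows. ∎

**Proof of Theorem 1(b).** Take $G=0$ in (5.1), and apply Lemma 5.1 to the barrier of Proposition 5.2. This gives $q_t\le Ct^{\beta-1}$ for $0<t\le1$. With $d=(n-1)(1-\beta)$, it follows that
$$\|\varphi_t-\varphi\|_\infty\le Kt,\qquad\|\Delta\varphi_t\|_\infty\le Ct^{-d}.$$

For $0<\gamma<2$, scaled interior estimates for $\Delta$ give the standard interpolation inequality
$$\|u\|_{C^\gamma}\le C_\gamma\|u\|_\infty^{1-\gamma/2}\big(\|u\|_\infty+\|\Delta u\|_\infty\big)^{\gamma/2}.$$
Hence $\|\varphi_1\|_{C^\gamma}\le C_\gamma$ and
$$\|\varphi_t-\varphi_{t/2}\|_{C^\gamma}\le C_\gamma t^{1-\gamma(1+d)/2}.$$
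Summing over $t=2^{-j}$ bounds $\|\varphi\|_{C^\gamma}$ whenever
$$\gamma<\frac2{1+d}=\frac{2}{n-(n-1)\beta}.$$
The right side is greater than $2/n$. ∎

## 6. Dini densities

**Lemma 6.1.** *On a compact Riemannian manifold of dimension $2n$ with $\operatorname{Ric}\ge-L/t$, the operator $R=(1-t\Delta)^{-1}$ satisfies*
$$\|\nabla Rf\|_\infty\le Ct^{-1/2}\|f\|_\infty,\qquad\|R\operatorname{div}Z\|_\infty\le Ct^{-1/2}\|Z\|_\infty$$
*for all smooth functions $f$ and vector fields $Z$, with $C=C(n,L)$.*

*Proof.* Rescale so that $t=1$. Then $R=\int_0^\infty e^{-s}e^{s\Delta}\,ds$. For $u=e^{s\Delta}f$, Bochner's formula shows that
$$\frac s{1+2Ls}|\nabla u|^2+\frac12u^2$$
is a subsolution of the heat equation. Hence $|\nabla u|\le C(1+s^{-1/2})\|f\|_\infty$.

For the heat kernel $p=p_s(x,\cdot)$, the Li–Yau inequality [LY] states that
$$\frac{|\nabla p|^2}p-2\partial_sp\le C(1+s^{-1})\,p.$$
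Integrating, and using $\int p=1$ and the Cauchy–Schwarz inequality, gives $\int|\nabla p|\le C(1+s^{-1/2})$. Integration by parts then yields $|e^{s\Delta}\operatorname{div}Z|\le C(1+s^{-1/2})\|Z\|_\infty$. Both estimates follow by integrating against $e^{-s}ds$. ∎

**Proof of Theorem 3.** Put $T=\operatorname{tr}_\omega\omega_\varphi$ and $S=\max T\ge n$. We first bound $S$. With $\beta$ from Proposition 5.2, set
$$t_j=2^{-j},\qquad r_j=t_j^{\beta/4},\qquad G_j=F^{(r_j)},\qquad\delta_j=\varpi(r_j)+r_j^2 .$$
The sequence $\delta_j$ is decreasing, and the Dini condition gives $\sum\delta_j<\infty$. We consider only $j\ge j_0$, where $j_0$ is large in terms of $X,\omega,K,\varpi$. In particular $\delta_j\le1$.

*Step 1: estimates for the regularization.* Fix $j$, and use (5.1) with $G=G_j$ and $0<t\le t_j$. Then $|h_t|\le\delta_j$, and we may take $b\le Cr_j^{-2}$. Thus $bt^\beta\le Cr_j^2$, so Lemma 5.1 applies to the barrier of Proposition 5.2. For $j_0$ large, it gives
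$$q_t\le Ct^{\beta-1},\qquad tbq_t\le C\delta_j\le\tfrac12. \tag{6.1}$$
Consequently
$$\operatorname{Ric}\omega_t=\operatorname{Ric}\omega-dd^c(G_j+h_t)\ge-b\omega-\omega_t/t\ge-2\omega_t/t .$$
Lemma 6.1 therefore applies to $R_t=(1-t\Delta_t)^{-1}$. This operator preserves order and constants.

Let $T_t=\operatorname{tr}_\omega\omega_t$. From (2.1), (5.2) and $q_tT_t\ge n$, we get
$$\Delta_tT_t\ge T_t\,\Delta_t\log T_t\ge\frac{T_t-T}t-bq_tT_t .$$
That is, $(1-t\Delta_t)T_t\le T+tbq_tT_t$. By (6.1) and the maximum principle,
$$T_t\le2S,\qquad T_t\le R_tT+C\delta_jS. \tag{6.2}$$

By the implicit function theorem, $\varphi_t$ depends smoothly on $t>0$. Differentiating (5.1) gives $\partial_t\varphi_t=R_th_t$. Since $\omega_t\le2S\omega$, Lemma 6.1 yields
$$|\nabla\partial_t\varphi_t|_\omega\le C\delta_j\sqrt{S/t}.$$
Let $\psi_j$ be the potential $\varphi_{t_j}$ constructed with $G_j$. Integrating in $t$, and using that $\varphi_t\to\varphi$ uniformly as $t\to0$, we obtain
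$$|\nabla(\psi_j-\varphi)|_\omega\le C\delta_j\sqrt{St_j}. \tag{6.3}$$

*Step 2: comparison of consecutive scales.* Put $S_j=\max\operatorname{tr}_\omega\omega_{\psi_j}$. We claim that
$$S_j\le S_{j-1}+C\delta_{j-1}S\qquad(j>j_0). \tag{6.4}$$
Take $t=t_j$, $G=G_j$ and $u=\varphi-\psi_{j-1}$. Then $T\le S_{j-1}+\Delta u$ and $|\Delta u|\le2S$. By (6.2), it suffices to prove that $|R_t\Delta u|\le C\delta_{j-1}S$.

Let $Z=e^{-h_t}\nabla u$, where the gradient is taken with respect to $\omega$. Since $\omega_t^n=e^{h_t+G_j}\omega^n$,
$$\operatorname{div}_{\omega_t}Z=e^{-h_t}\big(\Delta u+\langle\nabla G_j,\nabla u\rangle_\omega\big).$$
We have $|h_t|\le\delta_j$, $|\nabla G_j|\le C/r_j\le Ct^{-1/2}$ and $\omega_t\le2S\omega$. Together with (6.3) at index $j-1$, these bounds give
$$|\Delta u-\operatorname{div}_{\omega_t}Z|\le C\delta_{j-1}S,\qquad|Z|_{\omega_t}\le C\delta_{j-1}S\sqrt t .$$
The second estimate of Lemma 6.1 now proves (6.4).

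*Step 3: summation.* Since $\psi_j\to\varphi$ uniformly, the inequalities $n+\Delta\psi_j\le S_j$ pass to the limit as distributions. Thus $S\le\liminf S_j$. For every $J\ge j_0$, (6.4) gives
$$S\le S_J+CS\sum_{j\ge J}\delta_j .$$
Choose $J=J(X,\omega,K,\varpi)$ so that the last term is at most $S/2$. By (6.1), $S_J\le Ct_J^{-(n-1)}$. This bounds $S$. Since $\sigma_n(\omega_\varphi)\ge e^{-K}$, the forms $\omega_\varphi$ and $\omega$ are uniformly equivalent.

*Step 4: continuity of the real Hessian.* In a chart, let $\Phi$ be the sum of $\varphi$ and a fixed local potential of $\omega$. As in [WY], the eigenvalue bounds allow us to write the equation as
$$\min_{P\in\mathcal P}\frac1n\operatorname{tr}\big(P\cdot(\Phi_{i\bar j})\big)=\big(e^F\det(\omega_{i\bar j})\big)^{1/n}.$$
Here $\mathcal P$ is the set of Hermitian matrices of determinant one with eigenvalues in $[\Lambda^{-1},\Lambda]$, for a controlled constant $\Lambda$. The left side is a concave uniformly elliptic function of the real Hessian. By (F5), $D^2\varphi$ has a uniform bound and a uniform modulus of continuity. ∎

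## 7. Sharpness

**Proof of Theorem 1(c).** We use the Kähler cones over weighted Sasakian spheres (see [BG]), and verify the properties we need.

Choose $a_1\in(1,n)$ with $2/a_1<\gamma$. Then choose $a_2,\dots,a_n>0$ with $\sum_ia_i=n$. Define $U>0$ on $\mathbb C^n\setminus\{0\}$ by
$$\sum_i|z_i|^2U^{-a_i}=1,$$
and put $U(0)=0$. The function $U$ is continuous, is smooth away from $0$, and satisfies
$$U(r^{a_1}z_1,\dots,r^{a_n}z_n)=r^2U(z)\qquad(r>0). \tag{7.1}$$

We claim that $dd^cU>0$ away from $0$. By (7.1), it suffices to check this on $\{U=1\}$, which is the unit sphere. For $\ell=\log U$, implicit differentiation gives
$$\partial_i\ell=\frac{\bar z_iU^{-a_i}}{\sum_ja_j|z_j|^2U^{-a_j}}.$$
Thus $\ell$ is a defining function for the sphere that increases outward, so $dd^c\ell$ is positive definite on $\ker\partial\ell$. The holomorphic vector field $V=\sum a_iz_i\partial_i$ satisfies $V\ell\equiv1$, so it lies in the kernel of $dd^c\ell$. Therefore
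$$dd^cU=U(dd^c\ell+i\partial\ell\wedge\bar\partial\ell)>0.$$

Because $\sum a_i=n$, the function $\det(U_{i\bar j})$ is invariant under the dilations in (7.1). It therefore lies between two positive constants on $\mathbb C^n\setminus\{0\}$.

Take a coordinate ball in $X$ with $\omega=dd^c\Phi_0$ near its closure. Let $\zeta$ be a cutoff supported in the ball and equal to $1$ near $0$. For small $\eta>0$, the function
$$\Phi_1=\Phi_0+\eta\zeta\log|z|^2$$
is strictly plurisubharmonic away from $0$. Let $\Phi$ be a regularized maximum of $\Phi_1$ and $U-M$, with $M$ large. Then $\Phi$ is smooth and strictly plurisubharmonic away from $0$. It equals $U-M$ near $0$ and $\Phi_0$ near the boundary of the ball.

Extend $\Phi-\Phi_0$ by zero to $X$, and subtract its supremum to obtain $\varphi$. Since $\varphi$ is bounded, $\omega_\varphi^n$ has no mass at the origin [BT]. Hence $\varphi$ solves (1.1) with $F$ bounded and smooth outside one point. On the $z_1$-axis near $0$, the function $\varphi$ differs from $|z_1|^{2/a_1}$ by a smooth function. So $\varphi\notin C^\gamma$. ∎

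By the approximation in Section 2, these examples also rule out the corresponding a priori estimates for smooth $F$. By Sobolev embedding, they show that boundedness of $F$ does not give $W^{2,p}$ regularity for all $p$. Finally, continuity of $F$ does not give $\varphi\in C^2$. On the product of a curve with another Kähler manifold, (1.1) contains the Poisson equation on the curve, for which this failure is classical.
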